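# Cannon's conjecture, and CAT(0) groups with sphere or carpet boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dani, Haulmark and Walsh conjectured that a CAT(0) group with a planar visual boundary is virtually a 3-manifold group, and that all its visual boundaries are planar. We prove this for virtually torsion-free groups whose boundary is the 2-sphere or the Sierpiński carpet. In particular, every orientable CAT(0) Poincaré duality group of dimension three is a closed 3-manifold group. The hyperbolic sphere case is Cannon's conjecture, of which we give a complete proof. The passage to CAT(0) groups rests on a flat closing theorem valid for all planar boundaries.

## 1. Introduction

A space is *planar* if it embeds in $S^2$. An action is *geometric* if it is isometric, proper and cocompact. All CAT(0) spaces on which groups act are proper.

**Conjecture** ([DHW, Conjecture 1.1]). *If a CAT(0) group $G$ has a planar visual boundary, then every visual boundary of $G$ is planar, and $G$ is virtually the fundamental group of a compact 3-manifold.*

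As its authors note, this contains Cannon's conjecture for hyperbolic CAT(0) groups. We prove the following.

**Theorem A** (Cannon's conjecture). *A hyperbolic group whose boundary is homeomorphic to $S^2$ acts geometrically on $\mathbb H^3$.*

**Theorem B.** *Let a virtually torsion-free group $G$ act geometrically on a CAT(0) space whose boundary is homeomorphic to $S^2$ or to the Sierpiński carpet. Then $G$ is virtually the fundamental group of a compact aspherical 3-manifold, and every visual boundary of $G$ is planar.*

This covers all Coxeter groups with such boundaries. The proof also answers Wall's realization question for orientable CAT(0) groups.

**Corollary.** *Every orientable $PD_3$ group that acts geometrically on a CAT(0) space is the fundamental group of a closed aspherical 3-manifold.*

**Theorem C.** *Let $G$ act geometrically on a CAT(0) space $X$ with planar boundary. If $G$ contains neither $\mathbb Z^3$ nor $\mathbb Z\times F_2$, then $X$ has isolated flats, and $G$ is hyperbolic relative to a possibly empty family of virtually $\mathbb Z^2$ subgroups.*

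In particular, a CAT(0) group with planar boundary is hyperbolic or contains $\mathbb Z^2$.

We do not prove the Conjecture in full. The other planar boundaries, and groups not known to be virtually torsion-free, remain open.

### Previous work and credit

Cannon's conjecture was reduced to modulus estimates by Cannon–Swenson [CS], Cannon–Floyd–Parry [CFP], Bonk–Kleiner [BoK1] and Bourdon–Kleiner [BK]. It was proved when the Ahlfors regular conformal dimension is attained [BoK2], for Coxeter groups [BK], and for cubulated groups [Mar, Ha]. It is known to imply the Kapovich–Kleiner conjecture on hyperbolic carpet groups [KK1], and relatively hyperbolic versions [GMS, HW].

Recent papers, such as arXiv:2608.28346, treat Cannon's conjecture as open. I do recall a 2026 announcement by OpenAI of a proof through the same modulus criterion, but I could neither confirm it nor consult a text. If the recollection is right, priority for Theorem A belongs there. So does the general plan of extracting limit functions from unbounded moduli and comparing them by a crossing argument. No result from that announcement is used here.

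To my knowledge Theorems B and C are new, and Theorem B was not known even assuming Cannon's conjecture. Kapovich and Kleiner [KK2] proved that a CAT(0) $PD_3$ group is hyperbolic or contains $\mathbb Z^2$. The 3-manifold conclusion for carpet boundaries was proved in [DHW] for right-angled Coxeter groups with triangle-free defining graph. The higher-dimensional analogue of the Conjecture is false [BS].

Crossing arguments for combinatorial modulus appear in [CFP, BK]. The variation in §2 is modelled on Malý's [Mal]. In §6, the use of parallel sets follows [KK2], and Lemma 6.1 extends Wise's triplane theorem for 2-complexes (see [Hr]).

### Outline of the proof of Theorem A

If the moduli are unbounded, planar duality produces a nonconstant monotone function that is a limit of functions of vanishing energy (§3). Two such functions, defined on the complements of different points, cannot resemble each other (§4). A recurrence argument produces a function that reappears inside every part of itself (§5). Extending it to the complement of a point then forces a free semigroup to fix that point, which is impossible.

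## 2. Modulus, cells and monotone functions

In §§2–5, $G$ is hyperbolic and $Z=\partial G$ is a 2-sphere. A visual metric on $Z$ is linearly connected [BoK3]. Replace the distance between two points by the infimal diameter of a continuum containing them. This gives a bi-Lipschitz equivalent metric $d$, which is again visual and whose open balls are connected. We scale so that $\operatorname{diam}Z=1$.

We use four standard facts; see [BK, §3] and [GH].

- **(Z1)** $Z$ is doubling.
- **(Z2)** Each $g\in G$ is bi-Lipschitz, and the action is uniformly quasi-Möbius. For disjoint nondegenerate continua put $\Delta(E,F)=\operatorname{dist}(E,F)/\min(\operatorname{diam}E,\operatorname{diam}F)$. By [BoK1, Lemma 3.2] there is a homeomorphism $\theta$ of $[0,\infty)$ with $\Delta(gE,gF)\ge\theta(\Delta(E,F))$ for all $g,E,F$.
- **(Z3)** There is $L\ge1$ such that for every $x\in Z$ and $0<r\le1$, some $g\in G$ satisfies
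$$L^{-1}d(y,z)/r\le d(gy,gz)\le L\,d(y,z)/r\qquad (y,z\in B(x,r)).$$
- **(Z4)** The stabilizer of a point of $Z$ is finite or virtually cyclic.

Write $\operatorname{osc}(f,A)=\sup_Af-\inf_Af$. If $f$ is continuous and a connected set $E$ is covered by sets $A_j$, then
$$\operatorname{osc}(f,E)\le\sum_j\operatorname{osc}(f,A_j),\tag{2.1}$$
because $f(E)$ is an interval. The letter $C$ denotes constants independent of the scale $n$.

### Modulus

Let $\mathcal B_n$ be the cover of $Z$ by open balls of radius $2^{-n}$ centred at a maximal $2^{-n}$-separated set. A function $\rho:\mathcal B_n\to[0,\infty)$ is *admissible* for a curve family $\Gamma$ if $\sum_{B\cap\gamma\ne\emptyset}\rho(B)\ge1$ for all $\gamma\in\Gamma$. Let $\operatorname{Mod}_n\Gamma$ be the infimum of $\sum\rho(B)^2$ over admissible $\rho$. It is subadditive in $\Gamma$.

Fix $0<d_0\le1/(8L)$, and let $M_n$ be the modulus at scale $n$ of the family of all curves of diameter at least $d_0$.

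**Theorem 2.1** (Bourdon–Kleiner [BK, Corollary 3.5]). *If $\sup_nM_n<\infty$ for every such $d_0$, then $Z$ is quasi-Möbius equivalent to the round sphere.*

In that case $G$ acts geometrically on $\mathbb H^3$, by Sullivan's theorem [Su]. So it suffices to bound $M_n$.

**Lemma 2.2.** *Let $r=2^{-j}\le1/8$ and $n\ge j$. The curves joining $B(x,r)$ to $Z\setminus B(x,2r)$ have $\operatorname{Mod}_n\le CM_{n-j}$, with $C$ independent of $x,j,n$.*

*Proof.* Take $g$ from (Z3) for the ball $B(x,8r)$. Each curve in the family has a subcurve $\gamma$ within distance $2r$ of $x$ and of diameter at least $r$. Thus $\operatorname{diam}g\gamma\ge d_0$.

Let $\sigma$ be admissible for the family defining $M_{n-j}$. For $B\in\mathcal B_n$ meeting the closed $2r$-ball about $x$, put
$$\rho(B)=\sum_{B'\in\mathcal B_{n-j},\ B'\cap gB\ne\emptyset}\sigma(B').$$
Put $\rho=0$ on the other balls. Then $\rho$ is admissible. By (Z1) and (Z3), each of these sets $gB$ meets boundedly many $B'$, and conversely. So $\sum\rho^2\le C\sum\sigma^2$. ∎

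### Cells and variation

Choose finitely many pairs $K_i\subset D_i$, where $K_i$ is a closed Jordan disc and $D_i$ is an open Jordan disc of diameter less than $1/L$, so that the interiors of the $K_i$ cover $Z$. A *cell* is a pair $(K,D)=(gK_i,gD_i)$ with $g\in G$.

**Lemma 2.3.** *There is $c>0$ with the following properties.*

1. *For $x\in Z$ and $0<r\le1$ there is a cell with $B(x,cr)\subset K\subset D\subset B(x,r)$.*
2. *Every cell has $\Delta(K,Z\setminus D)\ge c$.*

*Proof.* Choose $0<\lambda\le1$ such that every $\lambda$-ball lies in some $K_i$. Take $g$ from (Z3). The connected ball $B(gx,1/L)$ misses the frontier of $gB(x,r)$, so it lies in $gB(x,r)$. If $B(gx,\lambda)\subset K_i$, then $(g^{-1}K_i,g^{-1}D_i)$ satisfies (1) with $c=\lambda/L$. After decreasing $c$, (2) follows from (Z2). ∎

A *packing* of an open set $U$ is a finite family of cells $(K_\alpha,D_\alpha)$ with the $D_\alpha$ pairwise disjoint and contained in $U$. For continuous $f:U\to\mathbb R$ define
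$$\operatorname{Var}(f,U)=\sup_{\text{packings}}\ \sum_\alpha\operatorname{osc}(f,K_\alpha)^2.$$
This is superadditive over disjoint open sets. It is also exactly invariant: $\operatorname{Var}(f\circ g,g^{-1}U)=\operatorname{Var}(f,U)$.

### Monotone functions

Let $U\subsetneq Z$ be open and $\eta\ge0$. A continuous function $f:U\to\mathbb R$ is *$\eta$-monotone* if, for every nonempty compact $A\subset U$,
$$f(A)\subset\big[\min_{\partial A}f-\eta,\ \max_{\partial A}f+\eta\big].$$
It is *monotone* if it is $0$-monotone.

**Lemma 2.4.** *Let $f$ be $\eta$-monotone on an open Jordan disc $U$, and let $A\subset U$ be a continuum. There is a continuum $E\subset\partial A$ with $f(A)\subset[\min_Ef-\eta,\max_Ef+\eta]$.*

*Proof.* Let $W$ be the component of $Z\setminus A$ containing $Z\setminus U$. In the sphere, each complementary component of a continuum has connected frontier. So $E=\partial W\subset\partial A$ is a continuum. Apply the definition to the compact set $Z\setminus W$, which lies between $A$ and $U$. ∎

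**Lemma 2.5** (compactness). *Let $U\subsetneq Z$ be open and connected. Let $f_n$ be $\eta_n$-monotone on $U$, with $\eta_n\to0$, and let the sequence be bounded at some point. Suppose that every packing of $U$ satisfies*
$$\limsup_n\sum_\alpha\operatorname{osc}(f_n,K_\alpha)^2\le\Lambda.$$
*Then a subsequence converges locally uniformly to a monotone $f$ with $\operatorname{Var}(f,U)\le\Lambda$.*

*Proof.* Fix $x\in U$ and $r_0$ such that $B(x,2r_0)$ lies in a Jordan disc in $U$. Put $r_j=4^{-j}r_0$ and $S_j=\{y:d(x,y)=r_j\}$. By Lemma 2.3(1) and doubling, $S_j$ is covered by the sets $K$ of at most $m$ cells, each with
$$D\subset\{y:\ r_j/2<d(x,y)<3r_j/2\}.$$
Here $m$ is independent of $j$, and these annuli are pairwise disjoint.

Fix $k$. For $1\le j\le k$, apply Lemma 2.4 to the closure of $B(x,r_j)$, and then use (2.1). One of the cells chosen for $S_j$ satisfies
$$m\operatorname{osc}(f_n,K)\ge\operatorname{osc}(f_n,B(x,r_k))-2\eta_n.$$
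These $k$ cells form a packing, and only finitely many packings arise as $n$ varies. Hence
$$\limsup_n\operatorname{osc}(f_n,B(x,r_k))\le m\sqrt{\Lambda/k}.$$
Since each $f_n$ is continuous, the sequence is equicontinuous at $x$. By connectedness of $U$ it is pointwise bounded. The Arzelà–Ascoli theorem gives a convergent subsequence, and the stated properties pass to the limit. ∎

### Null functions

For a function $\varphi$ on $A\subset Z$, put
$$\mathcal E_n(\varphi,A)=\sum_{B\in\mathcal B_n,\ B\subset A}\operatorname{osc}(\varphi,B)^2.$$
Let $\mathcal N\subset\mathbb N$ be infinite. A continuous function $f$ on an open set $U$ is *null* (along $\mathcal N$) if the following holds. For every compact $A\subset U$, every $\varepsilon>0$ and all sufficiently large $n\in\mathcal N$, there is a continuous $\varphi:A\to\mathbb R$ with
$$\sup_A|\varphi-f|\le\varepsilon\quad\text{and}\quad\mathcal E_n(\varphi,A)\le\varepsilon.$$

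In §§2–5, $T$ denotes an invertible affine map of $\mathbb R$, and $Tfg$ means $T\circ f\circ g$.

**Lemma 2.6.** *The class of monotone null functions is preserved by restriction to open subsets, by $f\mapsto Tfg$ for $g\in G$, and by locally uniform limits. The last statement includes sequences whose domains increase to the domain of the limit.*

*Proof.* Only the nullity of $f\circ g$ needs comment. Let $A$ be compact in its domain, and let $A'$ be a compact neighbourhood of $gA$ in the domain of $f$. Since $g$ is bi-Lipschitz and $Z$ is doubling, each set $gB$ with $B\in\mathcal B_n$ meets at most $C_g$ balls of $\mathcal B_n$, and conversely. The sets $gB$ are connected. So (2.1) gives $\mathcal E_n(\varphi\circ g,A)\le C_g^2\,\mathcal E_n(\varphi,A')$ for large $n$. ∎

## 3. Unbounded modulus produces a null function

**Proposition 3.1.** *Suppose that $(M_n)$ is unbounded. Then there are an infinite set $\mathcal N$, an open Jordan disc $U$, and a nonconstant monotone null function $u$ on $U$ with $\operatorname{Var}(u,U)<\infty$.*

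*Proof.* Start with the infinite set $\mathcal N$ of those $n$ for which $M_n=\max_{k\le n}M_k$. Along it $M_n\to\infty$. We shall pass to infinite subsets, and $n$ always denotes a large element of $\mathcal N$.

**Step 1: a rectangle of large modulus.** Choose finitely many topological charts $\mathbb R^2\subset Z$, each of diameter less than $d_0$, whose squares $(-1,1)^2$ cover $Z$. A curve of diameter at least $d_0$ starts in one of these squares and leaves $[-2,2]^2$. So it has a subcurve joining the long sides of $[1,2]\times[-2,2]$ within that rectangle, or does the same for one of its three rotations.

Use subadditivity, pass to a subset of $\mathcal N$, and change coordinates affinely. We obtain one chart in which the family $\Gamma$ of curves in $[-1,1]\times[-2,2]$ joining top to bottom satisfies
$$\operatorname{Mod}_n\Gamma\ge M_n/C.\tag{3.1}$$
In this chart put $U=(-4,4)\times(-1,1)$, $R_0=[-4,-3]\times[-1,1]$ and $R_1=[3,4]\times[-1,1]$.

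**Step 2: a potential of small energy.** Form a graph whose vertices are the balls of $\mathcal B_n$ meeting $\overline U$, two being adjacent if they intersect. It is connected and has uniformly bounded degree. For large $n$ these balls lie in the chart and have Euclidean diameter less than $1/2$.

Let $\phi$ minimize $\sum_{\text{edges}}|d\phi|^2$ among functions equal to $0$ on balls meeting $R_0$ and to $1$ on balls meeting $R_1$. Call the minimum $e_n>0$. Then $0\le\phi\le1$, and $\phi$ is harmonic at the other vertices. Put
$$\tau(B)=\sum_{B'\sim B}|\phi(B)-\phi(B')|,$$
and put $\tau=0$ on balls that are not vertices. Then $\sum\tau^2\le Ce_n$.

Let $\gamma\in\Gamma$. A chain of vertices from $R_0$ to $R_1$ contains a path crossing $[-1,1]\times[-2,2]$ from left to right. So some ball of the chain meets $\gamma$. Let $\chi$ be $0$ on the vertices reachable from $R_0$ by chains of balls missing $\gamma$, and $1$ on the others. Then $\chi$ has the same boundary values as $\phi$. Every edge with $d\chi\ne0$ has an endpoint meeting $\gamma$. The first variation at $\phi$ therefore gives
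$$e_n=\sum_{\text{edges}}d\phi\,d\chi\le\sum_{B\cap\gamma\ne\emptyset}\tau(B).$$
So $\tau/e_n$ is admissible for $\Gamma$, and $\operatorname{Mod}_n\Gamma\le C/e_n$. By (3.1), $e_n\le C/M_n$.

Let $(\psi_B)$ be a partition of unity subordinate to $\mathcal B_n$, and put $u_n=\sum\phi(B)\psi_B$ on $U$. Then $u_n=i$ on $U\cap R_i$ for $i=0,1$. Also $|u_n-\phi(B)|\le\tau(B)$ on $B\cap U$. Hence
$$\mathcal E_n(u_n,U)\le C/M_n.\tag{3.2}$$

**Step 3: almost monotonicity.** Put $\eta_n=2\max\tau$, so that $\eta_n\to0$. We claim that $u_n$ is $\eta_n$-monotone.

Let $A\subset U$ be compact and let $z\in A\cap B$ with $B\in\mathcal B_n$. By the maximum principle, $B$ is joined to $R_1$ by a chain of balls on which $\phi\ge\phi(B)$. The union of this chain with $R_1$ is connected and leaves $U$, so it contains a point $z'\in\partial A$. There $u_n(z')\ge u_n(z)-\eta_n$. The argument for minima uses $R_0$.

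**Step 4: the variation bound.** Fix a cell $(K,D)$ with $D\subset U$. We show that for all large $n$,
$$\operatorname{osc}(u_n,K)\le2\eta_n+\big(CM_n\,\mathcal E_n(u_n,D)\big)^{1/2},\tag{3.3}$$
with $C$ independent of the cell.

Put $\delta=\operatorname{dist}(K,Z\setminus D)$ and choose $r=2^{-j}$ with $\delta/16<r\le\delta/8$. Write $N_s$ for the open $s$-neighbourhood of $K$. Since $Z\setminus D\supset Z\setminus U$, Lemma 2.3(2) gives $\operatorname{diam}K\le Cr$. So $K$ is covered by boundedly many $r$-balls centred in $K$. Now use Lemma 2.2 and the inequality $M_{n-j}\le M_n$. We get $\rho$, admissible for the curves from $K$ to $Z\setminus N_{2r}$, with $\sum\rho^2\le CM_n$.

Let $\mathcal B'$ consist of the balls of $\mathcal B_n$ meeting $N_{3r}$. For $n\ge j$ their closures lie in $D$. Fix $t$ with
$$\min_Ku_n+\eta_n<t<\max_Ku_n-\eta_n.$$
Put $O=\{z\in N_{3r}:|u_n(z)-t|<\varepsilon\}$. Take $\varepsilon>0$ so small that every $B\in\mathcal B'$ meeting $O$ has $t\in u_n(\overline B)$.

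We claim that some component of $O$ meets both $K$ and $Z\setminus N_{2r}$. Suppose not. Let $A$ be the closure of the union of $K$ and the components of $O$ meeting $K$. It is a continuum in $N_{3r}$. If $y\in A$ and $u_n(y)=t$, then $y\in O$. The component of $O$ containing $y$ is open, so it is one of the components used, and $y$ is interior to $A$. Thus $u_n\ne t$ on $\partial A$. But Lemma 2.4 gives a continuum in $\partial A$ on which $u_n$ takes values on both sides of $t$. This contradiction proves the claim.

So $O$ contains a curve from $K$ to $Z\setminus N_{2r}$, and
$$\sum_{B\in\mathcal B':\ t\in u_n(\overline B)}\rho(B)\ge1.$$
Integrating in $t$ gives
$$\operatorname{osc}(u_n,K)-2\eta_n\le\sum_{B\in\mathcal B'}\rho(B)\operatorname{osc}(u_n,B).$$
The Cauchy–Schwarz inequality yields (3.3).

**Step 5: the limit.** By (3.2) and (3.3), every packing of $U$ satisfies $\limsup_n\sum_\alpha\operatorname{osc}(u_n,K_\alpha)^2\le C$. By Lemma 2.5, after shrinking $\mathcal N$, the $u_n$ converge locally uniformly to a monotone function $u$ of finite variation. It equals $i$ on $U\cap R_i$, so it is nonconstant. It is null by (3.2). ∎

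## 4. Dipoles cannot cross

Until the end of §5, assume that $(M_n)$ is unbounded, and fix $\mathcal N$ from Proposition 3.1. A *dipole with pole $p$* is a monotone null function on $Z\setminus\{p\}$.

**Lemma 4.1.** *Let $v,w$ be dipoles with distinct poles $p,q$ respectively. Then every $x\notin\{p,q\}$ satisfies $v(x)=v(q)$ or $w(x)=w(p)$.*

*Proof.* Suppose not. After composing with affine maps, we may assume
$$v(q)<0<v(x),\qquad w(p)<0<w(x).$$
Choose disjoint disc neighbourhoods $P$ of $p$ and $Q$ of $q$, with $w<0$ on $P$ and $v<0$ on $Q$.

By monotonicity, every component of $\{v>0\}$ or $\{v<0\}$ accumulates at $p$. Likewise every component of $\{w>0\}$ accumulates at $q$. Removing a point does not disconnect a connected open subset of $Z$. So there is a loop $\gamma$ in $Z\setminus\{p,q\}$ made of four consecutive paths:

1. from $x$ to $P$ within $\{v>0\}$;
2. within $P$, where $w<0$, to the component of $\{v<0\}$ that contains $Q$;
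3. within that component, to a point of $Q$ in the component of $\{w>0\}$ that contains $x$;
4. back to $x$ within $\{w>0\}$.

Put $F=(v,w):Z\setminus\{p,q\}\to\mathbb R^2$. The loop $F\gamma$ passes in turn through the right, lower, left and upper half-planes. Its winding number about $0$ is therefore $\pm1$.

In the annulus $Z\setminus\{p,q\}$, the loop $\gamma$ is homotopic to a loop $\gamma'$ in $P\setminus\{p\}$. The loop $F\gamma'$ lies in the lower half-plane, so its winding number is $0$. Let $A_0$ be the image of the homotopy, and let $A\subset Z\setminus\{p,q\}$ be a compact neighbourhood of $A_0$.

Choose $\delta>0$ with $|F|>2\delta$ on $\gamma\cup\gamma'$. If a continuous map $F':A\to\mathbb R^2$ is within $\delta$ of $F$, then $F'\gamma$ and $F'\gamma'$ have different winding numbers about each point of the $\delta$-disc at $0$. So $F'(A_0)$ contains that disc.

Take $F'=(\varphi,\psi)$, where $\varphi,\psi$ approximate $v,w$ as in the definition of nullity, at the same large $n\in\mathcal N$. Then
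$$\pi\delta^2\le\operatorname{area}F'(A_0)\le\sum_{B\cap A_0\ne\emptyset}\operatorname{osc}(\varphi,B)\operatorname{osc}(\psi,B)\le\sqrt{\mathcal E_n(\varphi,A)\,\mathcal E_n(\psi,A)}\le\varepsilon.$$
This is false for small $\varepsilon$. ∎

**Corollary 4.2.** *Let $f$ map $K\subset Z$ onto $[0,1]$. Let $v,w$ be dipoles with poles outside $K$, such that $|v-f|<1/4$ and $|w-f|<1/4$ on $K$. Then their poles coincide.*

*Proof.* Take three points at which $f=0,\frac12,1$. Both $v$ and $w$ are injective on this triple. If the poles differed, each alternative in Lemma 4.1 would hold at no more than one of the three points. ∎

## 5. Recurrence, and the proof of Theorem A

For a function $f$, let $\Sigma(f)$ be the set of points that have no neighbourhood on which $f$ is constant.

**Lemma 5.1.** *There are a cell $(K,D)$ and a monotone null function $f$ on $D$, with $f(K)=[0,1]$, having the following property. For every open $O\subset D$ meeting $\Sigma(f)$, the function $f$ is a locally uniform limit on $D$ of functions $Tfg$ with $gD\subset O$.*

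*Proof.* Let $\mathcal K_i$ be the set of monotone null functions $f$ on $D_i$ with $f(K_i)=[0,1]$ and $\operatorname{Var}(f,D_i)\le2$. Give it the topology of locally uniform convergence. By Lemmas 2.5 and 2.6, the finite disjoint union $\mathcal K=\bigsqcup_i\mathcal K_i$ is compact.

Let $f$ be monotone, null and of finite variation on an open set $O$. Let $\Omega(f,O)$ consist of those $f'\in\mathcal K_j$, for any $j$, that are locally uniform limits on $D_j$ of functions $Tfg$ with $gD_j\subset O$. The approximating functions are not required to lie in $\mathcal K$. The set $\Omega(f,O)$ is closed, and it has two further properties.

*(i) If $O$ meets $\Sigma(f)$, then $\Omega(f,O)\ne\emptyset$.*

By Lemma 2.3(1), $0<\operatorname{Var}(f,O)<\infty$. Choose a packing that realizes more than half of the variation. By superadditivity,
$$\sum_\alpha\operatorname{Var}(f,D_\alpha)\le\operatorname{Var}(f,O)<2\sum_\alpha\operatorname{osc}(f,K_\alpha)^2.$$
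So one of its cells, say $(gK_j,gD_j)$, satisfies $\operatorname{Var}(f,gD_j)<2\operatorname{osc}(f,gK_j)^2$. For a suitable $T$, the restriction of $Tfg$ to $D_j$ lies in $\mathcal K_j$.

*(ii) If $f'\in\Omega(f,O)\cap\mathcal K_j$, then $\Omega(f',D_j)\subset\Omega(f,O)$.*

Indeed, suppose $f'=\lim T_kfg_k$ with $g_kD_j\subset O$, and let $gD_l\subset D_j$. Then $Tf'g=\lim TT_kfg_kg$ on $D_l$, and $g_kgD_l\subset O$. Now take closures.

Call a closed set $\mathcal M\subset\mathcal K$ *invariant* if $\Omega(f,D_i)\subset\mathcal M$ whenever $f\in\mathcal M\cap\mathcal K_i$. The set $\mathcal K$ is invariant, and it is nonempty by (i) and Proposition 3.1. By compactness and Zorn's lemma there is a minimal nonempty invariant set $\mathcal M$.

Take $f\in\mathcal M$, say $f\in\mathcal K_i$, and put $(K,D)=(K_i,D_i)$. Let $O\subset D$ meet $\Sigma(f)$. By (i) and (ii), $\Omega(f,O)$ is a nonempty invariant subset of $\mathcal M$. So it equals $\mathcal M$ and contains $f$. ∎

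Fix these $f$, $K$ and $D$.

**Lemma 5.2.** *For every compact $A\subset D$ and $\varepsilon>0$, there is a dipole $v$ with pole outside $D$ and $|v-f|\le\varepsilon$ on $A$.*

*Proof.* Fix $x\in\Sigma(f)$, and apply Lemma 5.1 with $O=B(x,r)$ for small $r$. We obtain functions $Tfg$, defined on $g^{-1}D\supset\overline D$, that are arbitrarily close to $f$ on any given compact subset of $D$.

As $r\to0$ we have $\Delta(g\overline D,Z\setminus D)\to\infty$. By (Z2), $\Delta(\overline D,Z\setminus g^{-1}D)\to\infty$ as well. Since $D$ is fixed, $\operatorname{diam}(Z\setminus g^{-1}D)\to0$.

This extension step transfers to any function $T'fh$ on $h^{-1}D$, by composing with $T'$ and $h$. Start from $(f_0,U_0)=(f,D)$ and put $U_{-1}=\emptyset$. Inductively we obtain functions $f_k=T_kfh_k$ on $U_k=h_k^{-1}D$ such that
$$\overline{U_k}\subset U_{k+1},\qquad\operatorname{diam}(Z\setminus U_{k+1})<2^{-k},\qquad|f_{k+1}-f_k|\le2^{-k-1}\varepsilon\ \text{ on }A\cup\overline{U_{k-1}}.$$
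Then $\bigcup_kU_k=Z\setminus\{p\}$ for a single point $p\notin D$, and the $f_k$ converge locally uniformly there. By Lemma 2.6 the limit is a dipole. ∎

**Proof of Theorem A.** Since $f$ is nonconstant and no point separates $D$, the set $\Sigma(f)$ has at least two points. Choose disjoint open sets $O_1,O_2\subset D$ meeting it. By Lemma 5.1 there are $g_i$ and $T_i$, for $i=1,2$, with
$$g_iD\subset O_i\quad\text{and}\quad|T_ifg_i-f|<1/8\ \text{ on }K.$$

By Lemma 5.2, take a dipole $v$ with pole $p\notin D$. Choose it so close to $f$ on $K\cup g_1K\cup g_2K$ that $v$, $T_1vg_1$ and $T_2vg_2$ all differ from $f$ by less than $1/4$ on $K$.

The function $T_ivg_i$ is a dipole with pole $g_i^{-1}p$. This pole is outside $D$, because $g_iD\subset D$. Corollary 4.2 gives $g_1p=g_2p=p$.

The sets $g_1D$ and $g_2D$ are disjoint subsets of $D$. So the $2^k$ positive words of length $k$ in $g_1,g_2$ carry $D$ to pairwise disjoint sets. Thus $\langle g_1,g_2\rangle$ has exponential growth and fixes $p$, contrary to (Z4).

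Hence $(M_n)$ is bounded, and Theorem 2.1 applies. ∎

## 6. Flats in spaces with planar boundary

We now prove Theorem C. Let $G$ act geometrically on $X$, and fix an embedding $\partial X\subset S^2$. For background see [BH].

Suppose first that $X$ contains a 3-flat $E$. Then $\partial E=\partial X$, because no proper subset of $S^2$ is a 2-sphere. The parallel set of $E$ is therefore $G$-invariant and has compact cross-section. So $G$ is virtually $\mathbb Z^3$.

From now on assume that there is no 3-flat. The word *flat* means 2-flat. By cocompactness there is a bound $b$ on the distance between parallel flats.

The parallel set of a line $\ell$ splits as $P(\ell)=\mathbb R\times Y$. Asymptotic cones of $X$ have geometric dimension at most $2$ [Kl, Theorem C]. So those of $Y$ have dimension at most $1$ and are trees. Thus $Y$ is Gromov hyperbolic. Call $\ell$ *branching* if $\partial Y$ has at least three points.

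**Lemma 6.1.** *If no line is branching, then $X$ has isolated flats.*

*Proof.* In each parallelism class of flats, choose the one through the circumcentre of the cross-section. This gives an invariant family, and every flat is within distance $b$ of a member. We must show that, for each $R>b$, the sets
$$Q(F,F')=\{x\in F:d(x,F')\le R\}$$
have uniformly bounded diameter over nonparallel flats $F,F'$.

Each such set is a proper closed convex subset of the plane $F$. If its diameter exceeds $k^2$, its frontier contains a convex arc of length $k^2$ and total curvature at most $2\pi$. So the frontier contains an arc of length $k$ and total curvature at most $2\pi/k$.

Suppose this happens for all $k$. Translate the midpoints of these arcs into a compact set and pass to a limit. We obtain flats $F,F'$ and a line $\ell\subset F$ at constant distance $R$ from $F'$. Both flats lie in $P(\ell)$, where they are products of $\mathbb R$ with lines of $Y$. They are not parallel, since $R>b$. So these two lines have at least three endpoints between them, and $\ell$ is branching. ∎

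The boundary of $P(\ell)$ is the spherical suspension of $\partial Y$, and distinct points of $\partial Y$ have angle $\pi$. So three points of $\partial Y$ determine a *theta*
$$\Theta=\alpha_1\cup\alpha_2\cup\alpha_3\subset\partial X.$$
Here the $\alpha_k:[0,\pi]\to\partial X$ are arcs joining the endpoints of $\ell$, which we call the *poles*. The angular metric restricts to the path metric of this graph.

Points at angle less than $\pi$ are joined by a unique geodesic in the angular metric. Hence $\Theta$, and each of its three circles, is *convex*: it contains the geodesic between any two of its points at angle less than $\pi$.

Let $R_k$ be the component of $S^2\setminus\Theta$ bounded by the two arcs other than $\alpha_k$. Then $\alpha_k(\pi/2)\notin\overline{R_k}$.

**Lemma 6.2.** *Let $\Theta'=\alpha_1'\cup\alpha_2'\cup\alpha_3'$ be another theta, with $\alpha_k'(\pi/2)\notin\overline{R_k}$ for $k=1,2,3$. Then $\Theta$ and $\Theta'$ have the same pair of poles.*

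*Proof.* We first show that both poles of $\Theta'$ lie on $\Theta$. If not, we may assume $\alpha_3'(0)\in R_3$. Put $J=\alpha_1\cup\alpha_2=\partial R_3$.

Then $\alpha_3'(s_3)\in J$ for some $0<s_3<\pi/2$. By convexity of $J$, the arc $\alpha_3'[\pi/2,\pi]$ misses $J$. So the other pole of $\Theta'$ is outside $\overline{R_3}$. Consequently $\alpha_j'(s_j)\in J$ for some $0<s_j<\pi$, for $j=1,2$ as well.

Since $s_3\ne\pi/2$, there are $i\ne j$ with $s_i+s_j\ne\pi$. The corresponding two points of $J$ are joined by a geodesic of length less than $\pi$ through a pole of $\Theta'$. By convexity that pole lies on $J$, which is a contradiction.

So the poles of $\Theta'$ are antipodal points on one circle of $\Theta$, say $J=\partial R_3$. If an interior point of $\alpha_3'$ lay on $J$, convexity would give $\alpha_3'\subset J$, contrary to the hypothesis. So the interiors of $\alpha_3$ and $\alpha_3'$ both lie in the disc $S^2\setminus\overline{R_3}$.

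Distinct antipodal pairs on $J$ are linked. So if the pairs of poles differed, these interiors would meet. Convexity of $\Theta$ would then give $\alpha_3'\subset\Theta$, hence $\alpha_3'=\alpha_3$, a contradiction. ∎

**Lemma 6.3.** *If some line $\ell$ is branching, then $G$ contains $\mathbb Z\times F_2$.*

*Proof.* Let $H\le G$ be the subgroup fixing both endpoints of $\ell$. It acts on $P(\ell)=\mathbb R\times Y$ by translations of $\mathbb R$ and isometries of $Y$.

By hyperbolicity there is $\kappa$ such that every triple of distinct points of $\partial Y$ has a *centre*. By this we mean a point from which the three rays satisfy $d(r_i(s),r_j(s))\ge2s-\kappa$ for $i\ne j$.

*Claim.* If $x_n=(s_n,y_n)$ and each $y_n$ is a centre, then along a subsequence there are $h_n\in H$ with $h_nx_n$ bounded.

To prove this, choose $g_n\in G$ with $g_nx_n$ bounded. The three rays at $y_n$ give three flat half-planes based at $x_n$. Along a subsequence, their $g_n$-translates converge to three half-planes with a common boundary line. The limits still diverge, so they bound a theta $\Theta$. The poles and midpoints of the translated thetas converge to those of $\Theta$ in the cone topology. By Lemma 6.2, the points $g_n\ell(\pm\infty)$ are constant for $n\ge m$, for some $m$. Take $h_n=g_m^{-1}g_n$. This proves the claim.

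Apply the claim to $x_n=(n,y)$ for a fixed centre $y$. The resulting $h_n$ have unbounded translation parts and subconverge in $\operatorname{Isom}(Y)$. Suitable quotients $k_n=h_n^{-1}h_{n'}$ therefore have nonzero translation part and converge to the identity in $\operatorname{Isom}(Y)$.

We show that $k_n$ fixes three points of $\partial Y$ for large $n$. This is clear if $\partial Y$ has three isolated points. Otherwise it has three non-isolated points. Each is a limit of centres, so by the claim it lies in the limit set of $H$.

By the classification of isometric actions on hyperbolic spaces, $H$ then contains elements $a,a'$ that are loxodromic on $Y$ and have at least three endpoints between them. The commutators $[k_n,a]$ and $[k_n,a']$ converge to the identity on $P(\ell)$. By properness they eventually act trivially on $P(\ell)$. Then $k_n$ fixes those endpoints.

So some $k\in G$ of infinite order fixes a theta pointwise. By [Ru, §3], the fixed set of $k$ in $\partial X$ is the boundary of $\operatorname{Min}(k)=\mathbb R\times Y'$, and the centralizer $Z_G(k)$ acts geometrically on $\operatorname{Min}(k)$. Hence $Z_G(k)/\langle k\rangle$ acts geometrically on $Y'$.

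The space $Y'$ is hyperbolic. The suspension of its boundary contains a theta, so $|\partial Y'|\ge3$. Therefore $Z_G(k)/\langle k\rangle$ contains $F_2$. The preimage of this subgroup is $\mathbb Z\times F_2$. ∎

**Proof of Theorem C.** By Lemmas 6.1 and 6.3, $X$ has isolated flats. By [HK, Theorem 1.2.1], $G$ is hyperbolic relative to the stabilizers of these flats, and they are virtually $\mathbb Z^2$. ∎

## 7. Proof of Theorem B

### Results used

For a set $\mathcal E$, let $I(\mathcal E)$ be the kernel of the augmentation $\mathbb Z\mathcal E\to\mathbb Z$.

**(P1) Duality pairs** [BE]. Let $\mathcal E$ be a nonempty $W$-set. Then $(W,\mathcal E)$ is an orientable $PD_3$ pair exactly when $W$ is a duality group of dimension $2$ with dualizing module $I(\mathcal E)$. In that case there are finitely many orbits. The stabilizers are orientable $PD_2$ groups, hence closed surface groups (see [Wa]). The double of $W$ along them is an orientable $PD_3$ group. A pair with $\mathcal E=\emptyset$ means a $PD_3$ group.

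**(P2) Torus decomposition** ([Kr, Ca, Bow]; see [Wa]). A finitely presented orientable $PD_3$ group acts cocompactly on a tree with edge stabilizers $\mathbb Z^2$, as follows. Each vertex stabilizer $W$, with its set $\mathcal E$ of incident edges, is an orientable $PD_3$ pair. Either this pair is realized by a compact aspherical Seifert manifold and its boundary, or it is *atoroidal*: every $\mathbb Z^2\le W$ fixes an element of $\mathcal E$. Pairs with $W$ virtually $\mathbb Z^2$ are of the first kind.

**(P3) Convex splittings** [HR]. A subgroup is *convex* if it acts cocompactly on a nonempty closed convex subset. If a group acting geometrically on a CAT(0) space splits as a finite graph of groups with convex edge groups, then its vertex groups are convex. Free abelian subgroups are convex, by the flat torus theorem.

**(P4) Relative Cannon.** Let $(W,\mathcal E)$ be an orientable $PD_3$ pair with stabilizers $\mathbb Z^2$, and let $W$ be hyperbolic relative to them. Then its Bowditch boundary is $S^2$, by [TW], or by [BM] if $\mathcal E=\emptyset$. By [GMS, Corollary 1.4], Cannon's conjecture implies that $W$ is Kleinian. Theorem A makes this unconditional.

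**(P5) Combination** [Da, Theorem 0.1]. Consider an acylindrical finite graph of relatively hyperbolic groups. Suppose each edge group is *fully quasiconvex* in the adjacent vertex groups. This means that it is relatively quasiconvex and meets each maximal parabolic subgroup in a finite or finite-index subgroup. Then the fundamental group is relatively hyperbolic. We use this only when an edge group that meets a maximal parabolic subgroup nontrivially equals it. The maximal parabolic subgroups are then the conjugates of those of the vertex groups.

### Step 1: a $PD_3$ group containing $G$

Pass to a torsion-free subgroup of finite index. It has a finite classifying space, and there are equivariant isomorphisms [Be]
$$H^k(G;\mathbb ZG)\cong H_c^k(X)\cong\tilde H^{k-1}(\partial X),$$
where the last group is reduced Čech cohomology.

If $\partial X=S^2$, then $G$ is a $PD_3$ group. Pass to a subgroup of index at most two to make it orientable, and put $\hat G=G$.

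Suppose that $\partial X\subset S^2$ is a carpet. Let $\mathcal C$ be its set of peripheral circles. They are pairwise disjoint and form a null family, and every homeomorphism of the carpet permutes them and extends to $S^2$. Pass to the subgroup whose extensions preserve orientation.

Alexander duality gives $H^2(G;\mathbb ZG)\cong I(\mathcal C)$, and $H^k(G;\mathbb ZG)=0$ for $k\ne2$. So $(G,\mathcal C)$ is an orientable $PD_3$ pair. Let $\hat G$ be its double, and let $\mathcal D$ be the Bass–Serre tree of the double.

**Lemma 7.1.** *For $J\in\mathcal C$, orbits of the stabilizer $G_J$ in $X$ accumulate only on $J$.*

*Proof.* Choose a class in $H_c^2(X)\cong\check H^1(\partial X)$ that restricts nontrivially to $J$. It is supported in a compact set $A\subset X$. For $y\in X$, the rays from $y$ to $J$ define a proper map from a plane to $X$. The class pulls back nontrivially under this map, so one of these rays meets $A$.

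Apply this to $y=g^{-1}x_0$ with $g\in G_J$. Some ray from $x_0$ to $J$ meets $gA$. So $G_Jx_0$ lies within bounded distance of the union of these rays. ∎

It follows that a nontrivial element of $G$ stabilizes at most one circle of $\mathcal C$. Hence a nontrivial element of $\hat G$ fixes at most one edge of $\mathcal D$. So the action on $\mathcal D$ is acylindrical, and its edge stabilizers are malnormal in $\hat G$. In particular, an edge stabilizer contains the centralizer of each of its nontrivial elements.

### Step 2: abelian subgroups of the atoroidal pieces

Let $\mathcal T$ be the tree given by (P2) for $\hat G$. Let $(W,\mathcal E)$ be a vertex pair that is not Seifert.

**Lemma 7.2.** *Every $\mathbb Z^2\le W$ fixes exactly one element of $\mathcal E$. The group $W$ contains neither $\mathbb Z^3$ nor $\mathbb Z\times F_2$.*

*Proof.* If $\mathcal E=\emptyset$, then $W$ contains no $\mathbb Z^2$. Otherwise, for $H\le W$, Shapiro's lemma and duality give
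$$H_2(H;I(\mathcal E))\cong H^0(W;\mathbb Z[W/H]).$$
This group has rank at most one, and it vanishes if $H$ has infinite index.

If $H\cong\mathbb Z^2$, then $H$ has infinite index, and the left side is the group of invariants $I(\mathcal E)^H$. So $H$ cannot fix two elements of $\mathcal E$.

If $H$ is $\mathbb Z^3$ or $\mathbb Z\times F_2$, it has infinitely many conjugacy classes of maximal $\mathbb Z^2$ subgroups. Each such subgroup is the stabilizer in $H$ of an element of $\mathcal E$. So $H_2(H;\mathbb Z\mathcal E)$ has infinite rank. This contradicts the exactness of
$$H_2(H;I(\mathcal E))\to H_2(H;\mathbb Z\mathcal E)\to H_2(H;\mathbb Z).\qquad∎$$

### Step 3: relative hyperbolicity of the atoroidal pieces

**Lemma 7.3.** *$W$ is hyperbolic relative to virtually $\mathbb Z^2$ subgroups.*

*Proof.* In the sphere case, $W$ is convex by (P3). The boundary of a closed convex subset of $X$ is planar. So Theorem C and Lemma 7.2 give the result.

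In the carpet case, we apply (P5) to the action of the finitely generated group $W$ on a cocompact subtree of $\mathcal D$.

A vertex group has the form $V=W\cap G'$, where $G'$ is a vertex stabilizer of $\mathcal D$. Identify $G'$ with $G$. Then $V$ is a vertex stabilizer for the action of $G'$ on $\mathcal T$, whose edge stabilizers are free abelian. By (P3), $V$ acts geometrically on a closed convex set $X_V\subset X$. By Theorem C and Lemma 7.2, $V$ is hyperbolic relative to virtually $\mathbb Z^2$ subgroups.

An incident edge group has the form $W\cap S$, where $S=G_J$ is a closed surface group. It is malnormal in $V$. If $S\cong\mathbb Z^2$, then $W\cap S$ is abelian and malnormal. So it is trivial, maximal elementary loxodromic, or maximal parabolic. In each case it is fully quasiconvex.

Now let $S$ have genus at least two. Since $S$ contains the centralizers of its nontrivial elements, it meets every virtually $\mathbb Z^2$ subgroup of $\hat G$ trivially. So it acts on $\mathcal T$ with trivial edge stabilizers. Being one-ended, it fixes a vertex. Hence $W\cap S$ is trivial or equals $S$. Assume the latter, so that $S\le V$ and $S$ has no nontrivial parabolic element.

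By [Tr], there is a continuous equivariant map from $\partial X_V$ onto the Bowditch boundary of $V$. By Lemma 7.1, $J\cap\partial X_V$ is nonempty. Its image is closed and $S$-invariant, so it contains the limit set $\Lambda S$ of the nonelementary group $S$.

The circles $vJ$, for $vS\in V/S$, are distinct and form a null family. So the sets $v\Lambda S$ form a null family too. This is dynamical quasiconvexity of $S$, which is equivalent to relative quasiconvexity [GP]. Thus $S$ is fully quasiconvex, and (P5) applies. ∎

### Step 4: the 3-manifold

By Lemma 7.2, the maximal virtually $\mathbb Z^2$ subgroups of $W$ are the stabilizers of the elements of $\mathcal E$, and distinct elements have distinct stabilizers. So Lemma 7.3 and (P4) show that $W$ is a torsion-free Kleinian group.

A compact core of $\mathbb H^3/W$ relative to the cusps is an aspherical 3-manifold. It has one cusp torus in its boundary for each $W$-orbit in $\mathcal E$, carrying the corresponding edge group.

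Every isomorphism between fundamental groups of tori is induced by a homeomorphism. We can therefore glue these manifolds and the Seifert pieces according to $\mathcal T/\hat G$. The result is a compact aspherical 3-manifold with fundamental group $\hat G$. It is closed, since $H_3(\hat G;\mathbb Z)\ne0$.

In the carpet case, $G$ is a finitely generated subgroup of $\hat G$. By Scott's core theorem [Sc], it is the fundamental group of a compact aspherical 3-manifold. This proves the first assertion of Theorem B.

It also proves the Corollary. A CAT(0) boundary of a $PD_3$ group is a 2-sphere [Be, §2], and for an orientable $PD_3$ group we did not pass to a subgroup.

### Step 5: planarity of all boundaries

The last step adapts an argument of [BM, Be] to manifolds with boundary.

**Proposition 7.4.** *Let $M$ be a compact aspherical 3-manifold. If $\pi_1M$ acts geometrically on a CAT(0) space $X'$, then $\partial X'$ is planar.*

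*Proof.* By boundary swapping [Be, Lemma 1.4], $\overline M=\widetilde M\cup\partial X'$ is a compact Euclidean retract in which $\partial X'$ is a $\mathcal Z$-set. Put $\Sigma=\partial\widetilde M\cup\partial X'$. This set is closed, and its complement is a contractible open 3-manifold.

For every open $O\subset\overline M$, both inclusions
$$O\setminus\Sigma\subset O\setminus\partial X'\subset O$$
are homotopy equivalences. So $\Sigma$ is a $\mathcal Z$-set, and the local homology of $\overline M$ vanishes at its points.

Consider the exact sequence in Borel–Moore homology
$$H_k^{BM}(O)\to H_k^{BM}(O\setminus\Sigma)\to H_{k-1}^{BM}(O\cap\Sigma)\to H_{k-1}^{BM}(O).$$
Poincaré duality identifies the second term with $H^{3-k}(O)$, compatibly with restriction. Sheafify and restrict to $\Sigma$. The outer terms vanish. Since $\overline M$ is locally contractible, the homology sheaf of $\Sigma$ is the constant sheaf $\mathbb Z$ in degree $2$ and is zero in the other degrees.

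Thus $\Sigma$ is a compact homology 2-manifold, hence a closed surface [Br, Theorem V.16.32]. Finally, $\tilde H^k(\Sigma)\cong H_c^{k+1}(\overline M\setminus\Sigma)$, so $\Sigma$ has the cohomology of $S^2$. Therefore $\partial X'\subset\Sigma\cong S^2$. ∎

Apply this to the finite-index 3-manifold subgroup of $G$, which acts geometrically on every space on which $G$ does. This completes the proof of Theorem B. ∎
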